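# Finite-time merging of smooth patches for active scalar equations. Generalized SQG with a prescribed gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the generalized SQG equation on the plane with a small parameter $\alpha>0$. We prove that two bounded, disjoint patches with $C^\infty$ boundaries can collide in finite time, with no wall, strain or force. The gap between them can be prescribed in a large class of functions $\ell(t)$, which contains $e^{-1/|t|}$. Near the point of contact the contours stay close to the hyperbola $y^2=x^2+\ell(t)^2$, the curvature grows like $1/\ell(t)$, and right angles form when $\ell$ vanishes.

## 1. Introduction.

This paper concerns the transport equation

$$\theta_t+u\cdot\nabla\theta=0,\qquad u(z)=\int_{\mathbb R^2}\frac{(z-\zeta)^\perp}{|z-\zeta|^{2+\alpha}}\,\theta(\zeta)\,d\zeta,\qquad (v_1,v_2)^\perp=(-v_2,v_1).\tag{1.1}$$

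It is the two-dimensional Euler equation for $\alpha=0$ and the surface quasi-geostrophic equation (SQG) for $\alpha=1$. We consider centrally symmetric pairs of patches, $\theta=\mathbf 1_{\Omega(t)}+\mathbf 1_{-\Omega(t)}$.

Smooth Euler patches remain smooth forever [3, 4]. For $\alpha>0$ there is a local theory [10, 23], and for $0<\alpha<1$ patches with disjoint $H^3$ boundaries have a unique local $H^3$ evolution [19]. Córdoba, Fontelos, Mancho and Rodrigo [5] observed numerically that two patches can touch in finite time and form corners at that moment; see also [22]. Under various hypotheses, contact is known to require a loss of regularity [12, 14, 16].

Singularities have been proved to form for patches attached to the boundary of a half-plane [11, 17], and on the plane for patches that touch from the start [15]. Gómez-Serrano and Pasquariello [13] recently constructed self-similar interfaces that converge to a corner. I know of no earlier proof that bounded disjoint patches with $C^\infty$ boundaries can collide.

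The work closest to ours is Denisov's. In [6] he obtained double exponential merging of Euler patches under an external strain, and predicted contact in finite time for more singular kernels. He also suggested that merging patches should drift along a family of $V$-states that ends at a pair of right angles. In [7] he constructed such a family for the Euler contour equation with a cut-off. Its members are stationary curves near the hyperbolas $y=\sqrt{x^2+\lambda^2}$, normalized by their height $\lambda$ at $x=0$. We carry out this program for small $\alpha>0$, without a strain or a cut-off, and with $\lambda$ replaced by a prescribed function of time.

The main idea is to avoid the initial value problem. Fluid crosses the gap quickly and in one direction. We can therefore prescribe the height of the contour at $x=0$ for all times and solve outward in $x$. This problem is coercive, uniformly in the size of the gap. Since $\partial_t$ preserves its structure, the solution inherits the smoothness of $\ell$.

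Several ingredients have precedents. The leading-order strain of a cross goes back to [2, 6, 18], and a small exponent makes such a term dominant in [8]. Solving sideways from a prescribed trace is standard in control theory [21]. We use Friedrichs' multiplier method [9] and Angenent's parameter trick [1]. Blow-up at a prescribed rate along a family of stationary states appears for wave maps in [20].

Section 2 states the result. Section 3 sets up the equation and Section 4 describes the scheme. Sections 5–7 contain the estimates, and Section 8 completes the proof.

*Notation.* We write $a\times b=a_1b_2-a_2b_1$. A prime on a function of $(t,x)$ means $\partial_x$. The cut-off $0\le\chi\le1$ is smooth and even, equals $1$ on $[-\frac12,\frac12]$, and is supported in $(-1,1)$. Throughout,

$$\rho=\sqrt{x^2+\ell(t)^2},\qquad \tilde\rho=\sqrt{\xi^2+\ell(t)^2},\qquad \nu=x/\rho,\qquad U=\rho^{1-\alpha},\qquad [f]=|f|/\rho+|f'|.$$

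## 2. The main result.

Call a function $\ell\ge0$, smooth near $t=0$, *admissible* if $\ell(0)=0$ and

$$|\ell^{(n)}|\le C_{n,\beta}\,\ell^{1-\beta}\qquad\text{for all }n\ge1,\ \beta\in(0,1).\tag{2.1}$$

**Theorem 2.1.** *There is $\alpha_0>0$ with the following property. Let $0<\alpha<\alpha_0$ and let $\ell$ be admissible. Then there are $t_0>0$ and bounded Jordan domains $\Omega(t)$, $|t|\le t_0$, in the upper half-plane such that $\mathbf 1_{\Omega(t)}+\mathbf 1_{-\Omega(t)}$ is a weak solution of (1.1) and the following holds.*

*(i) In a fixed neighborhood of the origin, $\partial\Omega(t)$ is the graph $y=\rho+h(t,x)$, where*

$$h(t,0)=0,\qquad [h]+\rho|h''|\le C\alpha^{1/2}.$$

*(ii) On any time interval where $\ell>0$, the curve $\partial\Omega(t)$ is $C^\infty$ and depends smoothly on $t$. There*

$$\operatorname{dist}(\Omega(t),-\Omega(t))\sim\ell(t),\qquad \max_{\partial\Omega(t)}|\text{curvature}|\sim1/\ell(t).$$

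*(iii) If $\ell(t)=0$, the patches touch at the origin, and each has a corner of exactly $90$ degrees there.*

Take $\ell=e^{-1/|t|}$ and start at $t=-t_0$. By the uniqueness theorem of [19] quoted above, we obtain the following.

**Corollary 2.1.** *For every $0<\alpha<\alpha_0$ there are two bounded simply connected patches of equal strength, with $C^\infty$ boundaries and disjoint closures, which collide in finite time under (1.1). They remain $C^\infty$ until the collision, when their curvature blows up.*

**Remark.** The functions $\exp(-e^{1/|t|})$ and all higher towers are admissible. Every admissible gap closes faster than the self-similar rate $|t|^{1/\alpha}$. In these examples the patches separate for $t>0$ and are smooth again.

**Remark.** The proof uses the smallness of $\alpha$ in an essential way and does not reach SQG itself.

## 3. Preliminaries.

After a linear change of time, the velocity of the pair is

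$$u(z)=\frac12\oint_{\partial\Omega}K(z,\zeta)\,d\zeta=(\partial_2\psi,-\partial_1\psi),\qquad \psi(z)=\int_\Omega G(z,\zeta)\,d\zeta,\tag{3.1}$$

$$K=|z-\zeta|^{-\alpha}-|z+\zeta|^{-\alpha},\qquad G=\tfrac12\big(|z-\zeta|^{-\alpha}+|z+\zeta|^{-\alpha}\big).$$

We use a large constant $\Lambda_0$ and small parameters $\kappa,\alpha,\lambda,\varepsilon$, chosen in this order, with $\kappa\Lambda_0\le1$. Put

$$\delta=\alpha^{1/4},\qquad \omega=\alpha/1000.$$

Until Section 8, $\ell$ is a *positive* function on $\mathbb T=\mathbb R/\mathbb Z$ satisfying (2.1) and

$$\ell\le\lambda,\qquad |\ell^{(n)}|\le\ell^{1-\omega/2}\quad(1\le n\le7).\tag{3.2}$$

In Sections 3–6, constants are independent of $\alpha,\ell,\varepsilon$ unless stated otherwise. They depend on $\kappa$ only when two or more time derivatives enter the argument.

### 3.1. The contour equation

Fix a positively oriented Jordan curve $\Gamma(x)$, $x\in\mathbb R/P\mathbb Z$, with $\Gamma(x)=(x,|x|)$ for $|x|\le10$. Away from $x=0$, let it be smooth, regular and contained in the open upper half-plane. Moving at a suitable speed along a transversal field gives area-preserving coordinates $Z_0(x,y)$ near $\Gamma$, with

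$$Z_0(x,0)=\Gamma(x),\qquad Z_0(x,y)=(x,|x|+y)\quad\text{for }|x|\le10.$$

To make the transport speed positive everywhere, we let the coordinates slide along the curve. Put $\rho_*=\alpha^{1/\alpha}$. Choose a smooth $P$-periodic $c\ge0$, with $|c^{(j)}|\lesssim|x|^{1-j}$ near $0$, such that

- $c=0$ for $|x|\le\rho_*/2$, and $c=|x|$ for $\rho_*\le|x|\le\frac12$;
- $c\ge\frac12$ where $\operatorname{dist}(x,P\mathbb Z)\ge\frac12$, and $c=1$ where this distance is at least $\frac34$.

Choose $\tau\in C^\infty(\mathbb T)$ with $|\tau|\le\kappa$, $|\tau_t|\le1$, and $\tau=t$ for $|t|\le\kappa/2$. Let $X(\tau,x)$ be the flow of $-c$, and set

$$m=(\rho-|x|)\chi(2x),\qquad Z(t,x,y)=Z_0\big(X,\ m(t,X)+y/X_x\big).$$

These coordinates also preserve area. Near the origin, $y=0$ is the hyperbola.

Write the contour as $z=Z(t,x,H(t,x))$, and put $\tilde z=z(\xi)$. Since $X_\tau=-c(x)X_x$, the contour moves with the fluid for $|t|\le\kappa/2$ precisely when

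$$H_t+\Psi(t,H)=0,\qquad \Psi=X_x\,m_t(t,X)+(cH)'-N(H),\tag{3.3}$$

$$N(H)=z'\times u(z)=-\partial_x\,\psi(z)=\frac12\int_{\mathbb R/P\mathbb Z}\big(z'(x)\times z'(\xi)\big)K(z,\tilde z)\,d\xi.\tag{3.4}$$

A variation $f$ of $H$ removes the area $f\,dx$ from $\Omega$. Hence

$$DN\,f=-(Vf)'+\partial_x\int G(z,\tilde z)f(\xi)\,d\xi,\qquad V=u\times Z_y.\tag{3.5}$$

### 3.2. Opening the contour

If we solve outward from $x=0$ in both directions, the two solutions need not match on the far side. We let them overlap and add them instead.

Let $I=[-6,P-1]$. The *overlap* consists of $[-6,-1]$ and its translate by $P$. Each of its points $x$ has a twin $x^*=x\pm P$. Choose cut-offs on $I$ as follows:

- $\chi_1$ is supported in $[-4,P-3]$, and $\sum_n\chi_1(x+nP)=1$;
- $\chi_2$ is supported in $[-5,P-2]$ and equals $1$ on $\operatorname{supp}\chi_1$;
- $\chi_3=1$ on $[-5,P-2]$, and $\chi_3=0$ within $\frac14$ of the ends of $I$.

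Let $\Lambda(x)$ be $\Lambda_0$ times a fixed smooth nondecreasing function which vanishes for $|x|\le\frac14$ and equals $\operatorname{sgn}x$ for $|x|\ge\frac12$. For $h$ on $I$ and periodic $F$, put

$$\Pi h=\sum_n(\chi_2e^{\tau\Lambda}h)(x+nP),\qquad SF=\chi_1e^{-\tau\Lambda}F.$$

Then $\Pi S=1$, and $1-S\Pi$ vanishes outside the overlap. On the overlap the contour of $H=\Pi h$ is a graph over a translate of the coordinate $x$, and we define

$$\mathcal Qf=\chi_3\Big(Vf'-\frac12\int\chi(8(x-\xi))\big(|z-\tilde z|^{-\alpha}-1\big)f'(\xi)\,d\xi\Big).$$

This operator gives both copies of the arc the principal part of the true equation. Set

$$\Phi(t,h)=\Lambda h+S\Psi(t,\Pi h)+(1-S\Pi)(h'+\mathcal Qh).\tag{3.6}$$

We will solve

$$h_t+\Phi(t,h)=0\ \text{ on }\mathbb T\times I,\qquad h(t,0)=0.\tag{3.7}$$

For $|t|\le\kappa/2$ we have $(\Pi h)_t=\Pi(h_t+\Lambda h)$. Applying $\Pi$ to (3.7) therefore gives (3.3) for these times.

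### 3.3. Properties of the kernels

Let $\|v\|_{p,\gamma}$ be the norm of $\rho^\gamma v$ in $L^p(\mathbb T\times I,\ dt\,dx/\rho)$, where $p=2$ or $\infty$. In this subsection we assume

$$h(t,0)=0,\qquad [h]+\rho|h''|\le\delta.\tag{3.8}$$

Then $|z|\sim z_2\sim\rho$ and $|z-\tilde z|\sim d:=\operatorname{dist}(x-\xi,P\mathbb Z)$. Call the pair $(x,\xi)$ *near* if $d\le\min(\rho,\tilde\rho,1)/20$, and *far* otherwise.

For near pairs, $|z-\tilde z|=d|\Delta|$, where $\Delta$ is the mean of $z'$ between the two points and $|\Delta|\sim1$. For far pairs, $K$ is $\alpha(z\cdot\tilde z)$ times a smooth function of $|z\pm\tilde z|^2$, homogeneous of degree $-1-\alpha/2$. Consequently

$$|K|\,d\xi\lesssim U\,\mathcal K\,\frac{d\xi}{\tilde\rho},\qquad
\mathcal K=\begin{cases}\alpha(\rho/d)^{1/2}&\text{near},\\ \alpha(\tilde\rho/\rho)^2&\text{far},\ \tilde\rho\le\rho,\\ \alpha(\rho/\tilde\rho)^\alpha&\text{far},\ \tilde\rho\ge\rho.\end{cases}\tag{3.9}$$

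By Schur's test, $\mathcal K$ acts boundedly in $\|\cdot\|_{p,\gamma}$ for $0\le\gamma\le1$, uniformly in $\alpha$.

Below, $D$ is the derivative in $h$ and $\partial_t\Phi$ is taken with $h$ fixed. A dot denotes the total time derivative. Put

$$L=D\Phi(t,h),\qquad W=c+\chi_3V.$$

**Lemma 3.1.** *Let $i\ge0$, $s\ge1$, $\beta>0$, $\beta_j\ge0$, and $\gamma=i\beta+\beta_1+\dots+\beta_s\le1$. Then $|\partial_t^i\Phi|\le CU\rho^{-i\beta}$ and*

$$\big\|U^{-1}\partial_t^iD^s\Phi\,(f_1,\dots,f_s)\big\|_{p,\gamma}\le C\,\|[f_1]\|_{p,\beta_1}\prod_{j\ge2}\|[f_j]\|_{\infty,\beta_j}.\tag{3.10}$$

*The same bounds hold for $V$. Here $C$ depends on $i,s,\beta$ and the constants in (2.1). It is independent of $\alpha,\ell$ if $i\le6$ and $\beta\ge\omega/2$.*

*Moreover, $L=W\partial_x+B$, where for every $\eta>0$ and $0\le\gamma\le\frac12$,*

$$\|Bf/U\|_{p,\gamma}\le\eta\|f'\|_{p,\gamma}+C_\eta\|f/\rho\|_{p,\gamma}.\tag{3.11}$$

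*If $[h_t]\lesssim\rho^{-\beta}$ with $\beta\le\frac12$, then $\dot B$ satisfies (3.11) with $\gamma+\beta$ on the left.*

*Proof.* The two representations of $K$ can be differentiated with respect to the contour. Each variation $\hat z$ multiplies the bound (3.9) for the integrand of (3.4) by $[\hat z]$. This factor is evaluated at $x$, evaluated at $\xi$, or, for near pairs, averaged between them.

A variation $f$ of $h$ gives $[\hat z]\lesssim[\Pi f]$. An explicit derivative $\partial_t^j$ gives $[\hat z]\lesssim\rho^{-j\beta}$, by (2.1) or (3.2). Estimate all factors except $f_1$ by their suprema, and apply Schur's test, with Minkowski's inequality for the averages. This proves (3.10) for $N$. The integrals $V$ and $\mathcal Qh$ have the same form, and the local terms are immediate.

The first variation of $N$ consists of integrals and of the term

$$\hat z'\times u=-V(\Pi f)'+O(U|\Pi f|/\rho).$$

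Since $\chi_3=1$ on $\operatorname{supp}\chi_2$, the local first-order terms of $L$ add up to $Wf'$. Split each integral smoothly at $d\sim\eta^2\rho$. The inner part has norm $O(\eta)$ as an operator on $[f]$. In the outer part, one integration by parts in $\xi$ removes the derivative from $f$. This gives (3.11). The same splitting applies after one differentiation in $t$. ∎

**Lemma 3.2.** *We have $W\sim U$ on $I$. For $|x|\le\frac12$,*

$$W=U\big(1+O(\kappa+\delta)\big),\qquad W'=\rho^{-\alpha}\big(\nu+O(\kappa+\delta)\big).\tag{3.12}$$

*On $I$,*

$$\big|\partial_x\big(\Phi(t,h)-\Phi(t,0)\big)-Wh''\big|\lesssim(\alpha+\sup[h])\,\rho^{-\alpha}.\tag{3.13}$$

*If also $[h_t]\le\delta\rho^{-\omega}$, then*

$$|\dot W|\lesssim(\kappa+\alpha^{1/1000})\,U\rho^{-\omega}.\tag{3.14}$$

*Proof.* We claim that for $|x|\le\frac12$,

$$u(z)=(\rho^{-\alpha}-1)(z_2,z_1)+O(\alpha+\sup[h])\,U,\tag{3.15}$$

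and that the error obeys the same bound after applying $\rho\partial_x$.

By (3.9), the region $\tilde\rho\le4\rho$ contributes $O(\alpha U)$. For the derivative of its near part, substitute $\xi=x+\rho y$ before differentiating and use $\rho|z''|\lesssim1$. The region $|\xi|\ge1$ contributes $O(\alpha\rho)$. In between,

$$K=2\alpha(z\cdot\zeta)|\zeta|^{-2-\alpha}+O(\alpha\rho^3\tilde\rho^{-3-\alpha}),$$

and this expansion may be differentiated in $z$. There the contour differs from the wedge by a relative $C^1$ error $O(\sup[h]+\ell/\tilde\rho)$. Integrating the main term over both sides of the wedge gives $2^{-\alpha/2}(z_2,z_1)\,\alpha\int_\rho^1\xi^{-1-\alpha}d\xi$, up to $O(\alpha U)$. This proves (3.15). For $|x|\ge\frac18$, (3.9) similarly gives $u,\ \partial_xu=O(\alpha)$.

Since $\rho_*^\alpha=\alpha$, we have $c=\rho+O(\alpha U)$ and $c'=\nu+O(\alpha\rho^{-\alpha})$ for $|x|\le\frac12$. Also $V=u_1/X_x$ there, and $X_x=1+O(\kappa)$, with scaled derivatives $O(\kappa)$. This gives (3.12) and $W\sim U$.

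For (3.13), differentiate $(cH)'-z'\times u$. The terms containing $H''$ give $(c+V)H''$. By (3.15), the other terms differ from their values at $h=0$ by the stated error. On the overlap, the derivative of the integral in $\mathcal Qh$ is $O(\alpha)$.

Finally, sliding the coordinates changes $V$ as it changes any vector field. Thus $\dot V$ equals $\tau_t(c'V-cV')$ plus the variation of $V$ in the direction

$$X_xm_t(t,X)+H_t+\tau_t(cH)'.$$

That variation is $O(\delta U\rho^{-\omega})$ by Lemma 3.1. By (3.15), $c'V-cV'=O((\kappa+\delta)U)$ for $|x|\ge\rho_*$. For $|x|\le\rho_*$ it is $O(U)$, and there $\rho^\omega\lesssim\alpha^{1/1000}$. ∎

**Lemma 3.3.** *We have*

$$Lf=Wf'+(\Lambda+q)f+q_1f(x^*)-\mathrm{p.v.}\!\int_Ik(x,\xi)f(\xi)\,d\xi,$$

*with the following properties.*

*(a) For $|x|\le\frac12$, $q=W'+O(\kappa)$. For $|x|\ge\frac12$, the functions $q,q_1,W'$ are bounded independently of $\Lambda_0$. Also $q_1=0$ unless $x$ has a twin in $\operatorname{supp}\chi_2$.*

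*(b) For near pairs with $d=|x-\xi|$,*

$$k=-\frac\alpha2\,\chi_3(x)|z'(x)|^{-\alpha}\,\frac{\operatorname{sgn}(x-\xi)}{|x-\xi|^{1+\alpha}}+O(\alpha\rho^{-1}d^{-\alpha}).$$

*For the other near pairs, $k=O(\alpha d^{-\alpha})$.*

*(c) For far pairs, $|k|\lesssim\alpha\rho\max(\rho,\tilde\rho)^{-2-\alpha}$. If in addition $|x|<|\xi|\le\frac14$, then*

$$k=\frac\alpha2\,\rho\,\tilde\rho^{-2-\alpha}\Big((1+\nu^2)\operatorname{sgn}\xi+O(\kappa+\delta+\rho^2/\tilde\rho^2)\Big).$$

*(d) The kernel $k$ is Lipschitz in $\xi$, uniformly on sets where $d,|x|,|\xi|$ are bounded below.*

*Proof.* Outside the overlap we use (3.5), in which the kernel is $\partial_xG$. Part (b) follows from $|\Delta|=|z'(x)|(1+O(d/\rho))$. The first bound in (c) holds because $G$ is even in $z$. For $|z|\ll|\zeta|$ we have the differentiable expansion

$$G=|\zeta|^{-\alpha}+\frac\alpha2|\zeta|^{-4-\alpha}\big((2+\alpha)(z\cdot\zeta)^2-|z|^2|\zeta|^2\big)+O(\alpha|z|^4|\zeta|^{-4-\alpha}).$$

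For $z=(x,\rho)$ and $\zeta=(\xi,|\xi|)$,

$$2(z\cdot\zeta)^2-|z|^2|\zeta|^2=4x\rho\,\xi|\xi|,\qquad (x\rho)'=\rho(1+\nu^2).$$

This gives the second formula in (c).

On the overlap, integration by parts shows that $\mathcal Q$ has the same leading kernel as $-\chi_3DN$. So the singular parts of $S\,D\Psi\,\Pi$ and $S\Pi(\partial_x+\mathcal Q)$ cancel, up to commutators with $\chi_2e^{\tau\Lambda}$. These contribute to $q$ and $q_1$, and add kernels $O(\alpha d^{-\alpha})$.

It remains to vary the contour inside $\mathcal Qh$. Apart from the factor $\chi_3$, this expression is

$$\frac12\int\chi(8(x-\xi))\big(|z-\tilde z|^{-\alpha}-1\big)\big(h'(x)-h'(\xi)\big)\,d\xi$$

plus $h'$ times an integral with a nonsingular kernel. Since $h'$ is Lipschitz, the variation is $O(\alpha)\Pi f$ plus an integral operator with kernel $O(\alpha d^{-\alpha})$. All these kernels contain at most one derivative of $z$ or $h$ at $\xi$, which gives (d). ∎

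Define

$$E=\Phi(t,0),\qquad w_0=(\ell/\rho)^{\alpha/4}+\rho^{\alpha/4},\qquad \gamma_n=\alpha/20+n\omega\quad(0\le n\le6).$$

**Lemma 3.4.** *If $\lambda$ is small, then*

$$|E|+\rho|E'|\lesssim\alpha^{1/2}Uw_0,\tag{3.16}$$

$$\|\partial_t^nE/U\|_{2,\gamma_n}+\|\partial_t^nE/U\|_{\infty,n\omega}\lesssim\alpha^{1/2}\qquad(0\le n\le6).\tag{3.17}$$

*Proof.* The sliding only replaces a function $F$ by $X_xF(X)$, so for (3.16) we may take $\tau=0$. The term $m_t$ is $O(\alpha U\ell/\rho)$. The hyperbola is tangent to the field $(z_2,z_1)$, so (3.15) gives $N=O(\alpha U)$.

Now let $\ell\le|x|\le\frac18$ and $|\xi|\le\frac14$. The integrand in (3.4) is $(\xi/\tilde\rho-x/\rho)K$. If $x\xi>0$, the first factor is $O(\ell^2/\min(\rho,\tilde\rho)^2)$. If $x\xi<0$, the same gain comes from the factor $z\cdot\tilde z=x\xi+\rho\tilde\rho$ in $K$. Hence also $|N|\lesssim U\ell/\rho+\alpha\rho$. These bounds persist after applying $\rho\partial_x$, and together they give (3.16).

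By Lemma 3.1, $|\partial_t^nE|\lesssim U\rho^{-n\omega/2}$. So the region $\rho\le\eta$ contributes $o(1)$ to (3.17) as $\eta\to0$, except for the supremum with $n=0$, which is covered by (3.16).

For $\rho\ge\eta$, dominated convergence based on (3.9) shows that $\partial_t^nE$ tends uniformly, as $\lambda\to0$, to its value for $\ell\equiv0$. On the exact wedge the integrand of (3.4) vanishes: the tangents agree on the same side, and $K=0$ on opposite sides. So the limit is $O(\alpha\rho)$. Finally, $\|\alpha\rho^\alpha\|_{2,\gamma_n}\lesssim\alpha^{1/2}$. ∎

## 4. The scheme of the proof.

We replace $\partial_t$ by a bounded operator. Put

$$J_\varepsilon=(1+\varepsilon\operatorname{sgn}(x)\,\partial_t)^{-1},\qquad T_\varepsilon=\partial_tJ_\varepsilon=\varepsilon^{-1}\operatorname{sgn}(x)(1-J_\varepsilon).$$

The operator $J_\varepsilon$ is convolution in $t$ with a one-sided exponential probability density. We take $\varepsilon$ small in terms of $\min\ell$, so that $J_\varepsilon$ is uniformly bounded in our norms. Consider

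$$T_\varepsilon h+\Phi(t,h)=(1-\sigma)E,\qquad h(t,0)=0,\qquad 0\le\sigma\le1.\tag{4.1}$$

For $\sigma=0$ it has the solution $h=0$. Writing $h_n=\partial_t^nh$, we continue this solution in $\sigma$ within the set

$$[h]+\rho|h''|\le\delta,\qquad [h_j]\le\delta\rho^{-j\omega}\quad(j=1,2,3).\tag{4.2}$$

Three things are needed:

(a) a weighted $L^2$ estimate for $\mathcal L=T_\varepsilon+L$;

(b) a pointwise estimate with no loss at small scales, which keeps the solution in (4.2);

(c) bounds for all time derivatives, with $\alpha$ fixed.

We will use two elementary inequalities. First, (3.11) gives

$$\|[f]\|_{p,\gamma}\lesssim\|Lf/U\|_{p,\gamma}+\|f/\rho\|_{p,\gamma}\lesssim\|\mathcal Lf/U\|_{p,\gamma}+\|f/\rho\|_{p,\gamma}+\|f_t/\rho\|_{p,\gamma+\alpha}.\tag{4.3}$$

Second, $\rho$ is essentially constant on boxes of size $\sim\rho$ in $x$ and $\sim\rho^\omega$ in $t$. Sobolev's inequality in each variable on these boxes gives

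$$\|f/\rho\|_{\infty,\alpha/8}\lesssim\|[f]\|_{2,\alpha/10}+\|[f_t]\|_{2,\alpha/10}.\tag{4.4}$$

## 5. The linearized operator.

Let $f(0)=0$ and $\varphi=f/x$. Define an average over larger scales by

$$\mathcal A\varphi(x)=\frac\alpha2\int_{|x|<|\xi|<1/4}\varphi(\xi)\Big(\frac\rho{\tilde\rho}\Big)^\alpha\,|d\log\tilde\rho|.$$

By Lemma 3.3(c),

$$U^{-1}\int_{\rm far}kf\,d\xi=(1+\nu^2)\mathcal A\varphi+e,\tag{5.1}$$

$$|e|\lesssim\alpha\int\Big(\min\Big(\frac\rho{\tilde\rho},\frac{\tilde\rho}\rho\Big)^2+(\kappa+\delta)\Big(\frac\rho{\tilde\rho}\Big)^\alpha\mathbf 1_{\tilde\rho>\rho}\Big)|\varphi|\,\frac{d\xi}{\tilde\rho}+\alpha\rho^\alpha\int_{|\xi|>1/4}|f|\,d\xi.$$

### 5.1. Coercivity

**Lemma 5.1.** *Assume (3.8). Let $\alpha/20\le\gamma\le\alpha/10$ and $M=\rho^{2\gamma-1}/(xU)$. For each $t$ and each Lipschitz $f$ with $f(0)=0$,*

$$\int_IMf\,Lf\,dx\ge c_0\int_I\varphi^2\rho^{2\gamma-1}dx,\tag{5.2}$$

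*where $c_0>0$ is absolute. This remains true if $q_1$ is multiplied by a function bounded by $1$. Moreover, if $f(t,0)=0$, then*

$$\|f/x\|_{2,\gamma}\lesssim\|\mathcal Lf/U\|_{2,\gamma}.\tag{5.3}$$

*Proof.* Denote the integral on the right of (5.2) by $\|\varphi\|^2$.

*Local terms.* Integrate $MWff'$ by parts. There is no contribution from $x=0$. The contributions from the ends of $I$ are nonnegative, because $M$ has the sign of $x$. For $|x|\le\frac12$, we have $\Lambda M\ge0$, and (3.12) gives

$$\big(qM-\tfrac12(WM)'\big)f^2=\Big(\frac{1+3\nu^2}2+O(\kappa+\delta)\Big)\varphi^2\rho^{2\gamma-1}.$$

By Lemma 3.3(a), we can fix $\Lambda_0$ so large that the local terms on $|x|\ge\frac12$ contribute at least $2\int_{|x|\ge1/2}\varphi^2\rho^{2\gamma-1}dx$.

*Near pairs.* The remainders in Lemma 3.3(b) contribute $O(\alpha)\|\varphi\|^2$. Symmetrize the leading term in $x$ and $\xi$. For $F=\chi_3|z'|^{-\alpha}M$, we have

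$$|x\xi|\,|F(x)-F(\xi)|\lesssim|x-\xi|\,\rho^{2\gamma+\alpha-2}.$$

So the leading term is bounded by

$$C\alpha\iint_{\rm near}|x-\xi|^{-\alpha}\rho^{2\gamma+\alpha-2}|\varphi(x)\varphi(\xi)|\,dx\,d\xi\lesssim\alpha\|\varphi\|^2.$$

*Far pairs.* Schur's test and $\|\rho^\alpha\|\lesssim\alpha^{-1/2}$ give $\|e\|\lesssim(\kappa+\delta)\|\varphi\|$. By Cauchy–Schwarz, $|\mathcal A\varphi|\lesssim\alpha^{1/2}\rho^{-\gamma}\|\varphi\|$. Hence the main term of (5.1) contributes $O(\alpha^{1/2})\|\varphi\|^2$ on $|x|\le100\ell$, where the local coefficient $(1+3\nu^2)/2$ is at least $\frac12$.

On $|x|\ge100\ell$, the local coefficient exceeds $1.99$, and $\mathcal A\varphi$ uses only values of $\varphi$ from this region. In the variable $\log\rho$, Young's inequality bounds the norm of $\mathcal A$ by $\alpha/(\alpha+\gamma)\le20/21$. So the main term costs at most $1.91$ times the integral of $\varphi^2\rho^{2\gamma-1}$ over this region. This proves (5.2) for small $\kappa$ and $\alpha$.

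*The time derivative.* Substituting $f=J_\varepsilon f+\varepsilon\operatorname{sgn}(x)\partial_tJ_\varepsilon f$, we get

$$\int_{\mathbb T}Mf\,T_\varepsilon f\,dt=-\frac12\int_{\mathbb T}M_t(J_\varepsilon f)^2dt+\frac1\varepsilon\int_{\mathbb T}|M|(f-J_\varepsilon f)^2dt.\tag{5.4}$$

By (3.2), $|M_t/M|\lesssim\rho^{-\omega/2}(\ell/\rho)\le\lambda^{\alpha/2}U/|x|$. So the first term is absorbed by (5.2), and (5.3) follows. ∎

### 5.2. Rotations and the pointwise estimate

Lemma 5.1 loses a power of $\rho$. The cause is rotation invariance: an infinitesimal rotation of the hyperbola is $f=2x$, and the leading part of $L$ almost annihilates it. The next lemma removes the loss by subtracting a rotation at each scale.

**Lemma 5.2.** *Let $h$ satisfy (4.1) and (4.2), and fix $t$. Let either $\beta=0$ and $w=w_0$, or $0<\beta\le\alpha/8$ and $w=\rho^{-\beta}$. Suppose that $f$ is Lipschitz, $f(0)=0$, and*

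$$|Lf|\le Uw,\qquad |f|\le\rho^{1-\alpha/8}.$$

*Then $[f]\lesssim1$ in the first case, and $[f]\lesssim(\alpha/\beta)\rho^{-\beta}$ in the second.*

*Proof.* By (4.3), $[f]\lesssim\rho^{-\alpha/8}$.

Rotation of the contour corresponds to the variation $z\cdot z'$ of $H$, since

$$z^\perp=-(z\cdot Z_y)z'+(z\cdot z')Z_y.$$

The invariance of $\psi$ gives $\int G\,(z\cdot z')(\xi)\,d\xi=\nabla\psi\cdot z^\perp$. Hence, by (3.5),

$$DN(z\cdot z')=\big((z\cdot Z_y)N\big)'.$$

For $|x|\le\frac18$, (4.1), (4.2) and (3.16) give $|N|+\rho|N'|\lesssim\delta Uw_0$. Set

$$r=\chi(2x)\big(z\cdot z'-(z\cdot z')(0)\,\chi(x/\ell)\big).$$

Then $r(0)=0$, and $r'=2+O(\kappa+\delta)$ for $|x|\le\frac14$.

Since $(z\cdot z')(0)=O(\delta\ell)$, the correction at the origin contributes $O(\delta U\ell/\rho)$ to $Lr$. The outer cut-off and the term $(cr)'$ contribute $O(\rho)$. Thus

$$|Lr|\lesssim U\big(\rho^{\alpha/4}+\delta(\ell/\rho)^{\alpha/4}\big),\qquad |x|\le\tfrac18.\tag{5.5}$$

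On $|x|\le\frac14$, put

$$a=f/r,\qquad \bar a=\mathcal Aa,\qquad b=|a-\bar a|+|xa'|.$$

Then $|\bar a|\lesssim\rho^{-\alpha/8}$, the function $\bar a$ is even, and

$$\frac{d\bar a}{d\log\rho}=\alpha\Big(\bar a-\frac{a(x)+a(-x)}2\Big),\qquad \bar a(\tfrac14)=0.\tag{5.6}$$

Define

$$A=\sup\rho^\beta|\bar a|,\qquad \mathfrak w=w+\rho^{\alpha/8}+\delta A(\ell/\rho)^{\alpha/4}\rho^{-\beta},\qquad \mu=\sup b/\mathfrak w<\infty.$$

We claim that $\mu\lesssim1$. Clearly $b\lesssim\mathfrak w$ for $|x|\ge\frac18$, so fix $|x|\le\frac18$. Since $|d\log\mathfrak w/d\log\rho|\le\alpha/2$, (5.6) gives

$$|a(\xi)-\bar a(x)|+|\xi a'(\xi)|\lesssim\mu\,\mathfrak w(x)\max(\rho/\tilde\rho,\tilde\rho/\rho)^{\alpha/2}.\tag{5.7}$$

Evaluate $L$ at $x$ on the function $f-\bar a(x)r$, treating $\bar a(x)$ as a constant. Let $\varphi$ now be the quotient of this function by its argument. By (3.12), Lemma 3.3, (5.1) and (5.7), the result divided by $U$ is

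$$x\varphi'+(1+\nu^2)(\varphi-\mathcal A\varphi)+O\big((\kappa+\delta)\mu\mathfrak w+\rho^{\alpha/8}\big).$$

For the near integral we used that the leading kernel is odd. That integral is therefore bounded by $C\alpha U$ times the local supremum of $[\,\cdot\,]$.

Now $\varphi=(a-\bar a(x))\,r/\xi$. Replacing $r/\xi$ by $2$ produces an error of the same size, and $\mathcal A1=1+O(\rho^\alpha)$. Together with (5.5), this gives

$$|xa'+(1+\nu^2)(a-\bar a)|\lesssim\big(1+(\kappa+\delta)\mu\big)\mathfrak w.$$

By (5.6), $|x\bar a'|\le\alpha\mu\mathfrak w$. So $v=a-\bar a$ satisfies

$$|(x\rho v)'|=\rho\,|xv'+(1+\nu^2)v|\lesssim\rho\big(1+(\kappa+\delta)\mu\big)\mathfrak w.$$

Integrating from $0$ bounds $v$, and then $xa'$. We obtain $\mu\lesssim1+(\kappa+\delta)\mu$, which proves the claim.

Finally, (5.6) yields

$$|\bar a|\lesssim\alpha\int_\rho^1\mathfrak w\,d\log\tilde\rho\lesssim\alpha\int_\rho^1w\,d\log\tilde\rho+1+\delta A\rho^{-\beta}.$$

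The first term on the right is $O(1)$ if $w=w_0$, and at most $(\alpha/\beta)\rho^{-\beta}$ otherwise. The last term is absorbed. Since $[f]\lesssim|\bar a|+b$, the lemma follows. ∎

In the case $w=w_0$, the bound $b\lesssim\mathfrak w$ and (5.6) also give

$$\operatorname*{osc}_{x_1\le|x|\le x_2}\frac fr\lesssim x_2^{\alpha/8}+(\ell/x_1)^{\alpha/4},\qquad \ell\le x_1\le x_2\le\tfrac14.\tag{5.8}$$

## 6. Solving the regularized equation.

**Theorem 6.1.** *Equation (4.1) has a solution for $0\le\sigma\le1$, smooth in $(t,\sigma)$ with values in $W^{2,\infty}(I)$. It vanishes at $\sigma=0$ and satisfies (4.2) with $C\alpha^{1/2}$ in place of $\delta$.*

*Proof.* **1. Local continuation.** In this step constants may depend on $\varepsilon$ and $\min\ell$. Let $\mathcal X=\{f\in W^{2,\infty}(I):f(0)=0\}$.

Near the diagonal, each integrand in $\Phi$ is a sum of smooth functions of $z,\tilde z$, their derivatives and $\Delta$, multiplied by $1$ or $|x-\xi|^{-\alpha}$. Hence $\Phi$ is smooth in $(t,h)$ as a map from $\mathcal X$ to $W^{1,\infty}$, and also from $C^1$ to $C^0$.

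The splitting used for (3.11) writes $B:\mathcal X\to W^{1,\infty}$ as an operator of small norm plus one bounded from $C^1$ to $W^{1,\infty}$. Since $W\partial_x$ is an isomorphism, $L+\varepsilon^{-1}\operatorname{sgn}x$ is Fredholm of index zero, and

$$\|f\|_{W^{2,\infty}}\le C\big(\|Lf\|_{W^{1,\infty}}+\|f\|_{C^1}\big).\tag{6.1}$$

By (5.2), $L+\varepsilon^{-1}\operatorname{sgn}x$ is invertible for each $t$. The operator $\operatorname{sgn}(x)J_\varepsilon$ is compact from $C(\mathbb T;\mathcal X)$ to $C(\mathbb T;W^{1,\infty})$. So $\mathcal L$ has index zero between these spaces, and it is invertible by (5.3).

The implicit function theorem therefore continues any solution that lies strictly inside (3.8). At fixed $t$, it also expresses $h$ locally as a smooth function of $t$, $\sigma$ and $\operatorname{sgn}(x)J_\varepsilon h$. As $J_\varepsilon$ gains a time derivative, $h$ is smooth in $(t,\sigma)$.

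Assume now that (4.2) holds on $[0,\sigma]$. We improve it in the next three steps.

**2. The derivative in $\sigma$.** By (3.14) and Lemma 3.1,

$$\|\dot Lf/U\|_{2,\gamma+\omega}\le\eta_1\|[f]\|_{2,\gamma}+C\|f/\rho\|_{2,\gamma},\tag{6.2}$$

where $\eta_1$ is as small as we wish once $\kappa$ and $\alpha$ are small.

The function $g=\partial_\sigma h$ solves $\mathcal Lg=-E$. Differentiate this $n\le3$ times in $t$, and put $g_n=\partial_t^ng$. By (3.10), (3.17), (4.2) and (6.2),

$$\|\mathcal Lg_n/U\|_{2,\gamma_n}\le n\eta_1\|[g_{n-1}]\|_{2,\gamma_{n-1}}+C\Big(\alpha^{1/2}+\|g_{n-1}/\rho\|_{2,\gamma_{n-1}}+\sum_{j\le n-2}\|[g_j]\|_{2,\gamma_j}\Big),$$

where terms with negative indices are absent.

Estimate the first term on the right by (4.3), and absorb the resulting multiple of $\|g_n/x\|_{2,\gamma_n}$ by (5.3). The constants in these two inequalities do not depend on $\kappa$. Induction gives

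$$\|g_n/x\|_{2,\gamma_n}\lesssim\alpha^{1/2}\quad(n\le3),\qquad \|[g_n]\|_{2,\gamma_n}\lesssim\alpha^{1/2}\quad(n\le2).$$

By (4.4), $|g|+|g_t|\lesssim\alpha^{1/2}\rho^{1-\alpha/8}$. With (3.16), this gives

$$|Lg|=|E+T_\varepsilon g|\lesssim\alpha^{1/2}Uw_0.$$

Lemma 5.2 now yields $[g]\lesssim\alpha^{1/2}$. Integrating in $\sigma$, we obtain

$$\sup[h]+\|[h]\|_{2,\gamma_0}\lesssim\alpha^{1/2}.\tag{6.3}$$

**3. Time derivatives in $L^2$.** Write (4.1) as

$$T_\varepsilon h+\Phi(t,h)-\Phi(t,0)=-\sigma E,$$

and differentiate $n\le6$ times. Apart from $\mathcal Lh_n$ and $\sigma\partial_t^nE$, we get three kinds of terms.

- The term $(\partial_t^n\Phi)(t,h)-(\partial_t^n\Phi)(t,0)$ is controlled by (3.10) and (6.3).
- For $n\ge2$, the terms containing $h_{n-1}$ add up to $n\dot Lh_{n-1}$, minus $D^2\Phi(h_1,h_1)$ if $n=2$. They are handled by (6.2) and the smallness of $\delta$.
- The other terms contain only $h_j$ with $1\le j\le n-2$. In (3.10), we put the highest of these in $L^2$. The remaining factors have order at most $3$ and are bounded by (4.2).

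In every term the exponents add up to $\gamma_n$. The induction of step 2 gives

$$\|h_n/x\|_{2,\gamma_n}+\|\mathcal Lh_n/U\|_{2,\gamma_n}\lesssim\alpha^{1/2},\qquad 1\le n\le6.\tag{6.4}$$

**4. Pointwise bounds.** By (4.3) and (4.4), $|h_n|\lesssim\alpha^{1/2}\rho^{1-\alpha/8}$ for $n\le4$. Take $j=1,2,3$ in turn. The differentiated equation, (3.10), (3.17) and (6.3) give $|Lh_j|\lesssim\alpha^{1/2}U\rho^{-j\omega}$. By Lemma 5.2,

$$[h_j]\lesssim\alpha^{1/2}\rho^{-j\omega}.$$

Finally, differentiate (4.1) in $x$. By (3.13), (3.16) and the bounds just proved, $\rho|h''|\lesssim\alpha^{1/2}$.

Since $C\alpha^{1/2}\le\delta/2$, the solution cannot leave (4.2). By (6.1), $g$ is bounded in $C(\mathbb T;\mathcal X)$ uniformly in $\sigma$. So the solution has a limit at the end of any interval of existence, and step 1 continues it up to $\sigma=1$. ∎

## 7. Time derivatives of all orders.

Now $\alpha$ is fixed and $\sigma=1$. Constants may depend on $\alpha$, on the order of differentiation, and on the constants in (2.1). They do not depend on $\varepsilon$ or $\min\ell$.

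**Theorem 7.1.** *For every $n$ and $\beta>0$, we have $[h_n]\le C\rho^{-\beta}$, provided $\varepsilon$ is small in terms of $n$ and $\min\ell$.*

*Proof.* For $n\ge7$, put $\gamma_n=\gamma_{n-1}+2^{-n}\omega$. Then $\gamma_n<\alpha/10$. We prove by induction that the left side of (6.4) is bounded for every $n$.

Suppose this is known up to order $n-1$, where $n\ge7$. By (4.3), $\|[h_j]\|_{2,\gamma_j}\le C$ for $j\le n-2$. The argument of step 4 above applies with arbitrarily small exponents, and gives

$$[h_j]\le C_\beta\rho^{-\beta}\qquad\text{for all }\beta>0,\ j\le n-4.\tag{7.1}$$

So the induction will prove the theorem.

**1. The equation at top order.** Put $f=h_n$ and $\gamma=\gamma_n$. Call $F$ *negligible* if for every $\eta>0$,

$$\|F/U\|_{2,\gamma}\le\eta\|f/x\|_{2,\gamma}+C_\eta.$$

Since $\lfloor n/2\rfloor\le n-4$, (3.10) and (7.1) show that $\mathcal Lf+n\dot Lh_{n-1}$ is negligible.

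By (4.3), $\|[h_{n-1}]\|_{2,\gamma_{n-1}}\le C(1+\|f/x\|_{2,\gamma})$. So (3.11) makes $Bh_{n-1}$ and $\dot Bh_{n-1}$ negligible. Also

$$Wh_{n-1}'=-J_\varepsilon f-Bh_{n-1}+\mathcal Lh_{n-1},\tag{7.2}$$

and $|\dot W/W|\le C_\beta\rho^{-\beta}$ for every $\beta>0$. Therefore

$$T_\varepsilon f+Lf-n\frac{\dot W}WJ_\varepsilon f\quad\text{is negligible}.\tag{7.3}$$

**2. A weight.** For large $n$, the last term in (7.3) is not small. To remove it, we construct a function $\Theta(t,x)$, with bounded Lipschitz norm, such that

- $\Theta=0$ for $|x|\le x_n$, where $x_n>0$;
- $\Theta(t,x)\ge\Theta(t,x^*)$ whenever $x^*\in\operatorname{supp}\chi_2$;
- $\operatorname{sgn}(x)\big(\Theta_t+W\Theta'-n\dot W/W\big)\ge-\frac{c_0}4\,U/|x|$.

For $|x|\le x_n$, the last inequality holds with $\Theta=0$ if $x_n$ is small, because $|x\dot W/W|/U\le C|x|^{\alpha/2}$.

On $[-6,-1]$, let $W_*=1+V$. It is Lipschitz and has a bounded second time derivative, so $\dot W_*$ is uniformly Hölder continuous. Solve

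$$\partial_t\Theta_0+W_*\Theta_0'=F_0,\qquad \Theta_0(t,-6)=0,$$

where $F_0$ is a sufficiently fine mollification of $n\dot W_*/W_*$. Use $\Theta_0$ on both copies of the overlap, and extend it to a Lipschitz function that vanishes for $|x|\le\frac12$. The required inequality then holds on $[-5,-2]$ and $[P-5,P-2]$, where $W=W_*$.

Now add a piecewise linear function of $x$ that is nondecreasing away from $0$. Let it vanish for $|x|\le x_n$, take one and the same constant value on those two intervals, and be steep everywhere else. The sum $\Theta$ has all three properties.

**3. The energy estimate.** Put $v=e^{-\Theta}f$. By Lemma 3.3,

$$e^{-\Theta}Lf=L^\sharp v+W\Theta'v-\mathcal Cf,\qquad \mathcal Cf=\int k(x,\xi)\big(e^{-\Theta(x)}-e^{-\Theta(\xi)}\big)f(\xi)\,d\xi.$$

Here $L^\sharp$ is $L$ with $q_1$ multiplied by $e^{\Theta(x^*)-\Theta(x)}\le1$. So (5.2) applies to $L^\sharp$.

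Multiply (7.3) by $Me^{-2\Theta}f$ and integrate, using (5.4) with $Me^{-2\Theta}$ in place of $M$. The last term of (5.4) carries the factor $\varepsilon^{-1}$. For small $\varepsilon$, it absorbs, together with (5.2), the errors made by interchanging $f$ and $J_\varepsilon f$ in the other terms. The third property of $\Theta$ then gives

$$\|f/x\|_{2,\gamma}\le C+C\|\mathcal CJ_\varepsilon f/U\|_{2,\gamma}.$$

It remains to show that $\mathcal CJ_\varepsilon f$ is negligible. The kernel of $\mathcal C$ vanishes when $|x|,|\xi|\le x_n$, and it is $O(\rho\,d^{-\alpha})$ everywhere. Cut away neighborhoods of $d=0$, of $x=0$, of $\xi=0$, and of the ends of $I$ in $\xi$. By Schur's test and Cauchy–Schwarz, the removed part has arbitrarily small norm from $\|\cdot/x\|_{2,\gamma}$ to $\|\cdot/U\|_{2,\gamma}$.

The remaining kernel is Lipschitz in $\xi$ by Lemma 3.3(d), and all weights are comparable to $1$ on its support. Substitute $J_\varepsilon f$ from (7.2). The term $Wh_{n-1}'$ gives a bounded contribution after integration by parts, and the other two terms are negligible.

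Thus $\|f/x\|_{2,\gamma}\le C$. The differentiated equation then bounds $\|\mathcal Lf/U\|_{2,\gamma}$, which completes the induction. ∎

## 8. The proof of the main theorem and regularity of solutions.

*Proof of Theorem 2.1.* Admissibility is preserved by the change of time made in Section 3. Given an admissible $\ell$, define

$$\hat\ell(t)=\ell\big(t\chi(t/t_1)\big)\qquad(|t|\le\tfrac12),$$

and extend it periodically. By (2.1), $\ell$ vanishes to infinite order at $0$, and

$$|\hat\ell^{(n)}|\le C_{n,\beta}\,t_1^{1-n}\hat\ell^{1-\beta}.$$

Fix $t_1$ small. Then, for large $j$, the functions $\ell_j=\hat\ell+1/j$ satisfy (3.2), and they satisfy (2.1) uniformly in $j$.

Apply Theorems 6.1 and 7.1 to $\ell_j$, with $\varepsilon_j\to0$ fast enough. A subsequence of the solutions converges to a function $h$, together with all time derivatives and one $x$-derivative, locally uniformly where $\rho>0$. The bounds of both theorems pass to the limit. By (3.9) and dominated convergence, $h$ solves (3.7) where $\rho>0$.

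Let $t_0=\min(\kappa,t_1)/2$. For $|t|\le t_0$, the function $H=\Pi h$ solves (3.3) with the given $\ell$. Its contour is a Jordan curve, Lipschitz in $(t,x)$, whose normal velocity is that of the fluid. It therefore defines a weak solution of (1.1).

For $|x|\le\rho_*/2$ we have $z=(x,\rho+h)$, which gives (i). The estimates in (ii) follow from

$$z_2\sim\rho,\qquad |z''|\lesssim1/\rho,\qquad \rho''|_{x=0}=1/\ell,\qquad \rho|h''|\lesssim\alpha^{1/2}.$$

*Smoothness.* Consider times at which $\ell>0$. The function $H'$ is Lipschitz in $x$, and all its time derivatives are bounded. By interpolation, $H$ is smooth in $t$ with values in $C^1(\mathbb R/P\mathbb Z)$.

The map $\Psi(t,\cdot):C^1\to C^0$ is smooth. Its derivative is $(c+V)\partial_x$ plus a compact operator, and $c+V>0$. So, for a Fourier projection $\pi$ of large enough finite rank, the map $H\mapsto(\Psi(t,H),\pi H)$ has an injective Fredholm derivative. It therefore has a smooth local left inverse.

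The translate $H^a=H(t,\cdot+a)$ solves the same equation in translated coordinates, and these depend smoothly on $(t,a)$. Locally, then,

$$H^a=\mathcal G(t,a,H_t^a,\pi H^a),$$

with $\mathcal G$ smooth and $C^1$-valued. Suppose $H$ is smooth in $t$ with values in $C^k$. Then $H_t^a$ is smooth in $t$ and $C^k$ in $a$, with values in $C^0$. The formula shows that $H$ is smooth in $t$ with values in $C^{k+1}$. By induction $H\in C^\infty$, which completes (ii).

*The angle.* Let $\ell(t)=0$, and return to the solutions of (4.1) for $\ell_j$. For $\ell_j(t)\ll R\ll\rho_*$, each of the two branches of the contour meets the circle $|z|=R$ once. Denote the polar angles of these points by $\vartheta_\pm(R,\sigma)$.

At these points $r=z\cdot z'$ is the variation produced by a unit rotation. Hence $\partial_\sigma\vartheta_\pm=g/r$. At $\sigma=0$, the angles are $\pi/4$ and $3\pi/4$, up to $O(\ell_j^2/R^2)$.

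Apply (5.8) to $g$, integrate in $\sigma$, and let $j\to\infty$. For $0<R\le R_0$, all values of

$$\vartheta_+(R)-\pi/4\qquad\text{and}\qquad\vartheta_-(R)-3\pi/4$$

lie in one interval of length $O(R_0^{\alpha/8})$. These two quantities thus have a common limit as $R\to0$. The two branches have tangents at the origin, and these tangents are perpendicular. This proves (iii). ∎
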